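\documentclass[12pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Pd}{\C\mathbb{P}^2}

\title[Connections of Lauricella type and Hirzebruch's question]{Connections of Lauricella type and Hirzebruch's question on line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{connections, reflection groups, line arrangements, character varieties, hypergeometric functions}
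\subjclass[2020]{14N20, 20F55, 32S22, 33C70, 34M35, 34M60}

\begin{document}

\begin{abstract}
Braids act on the $\mathrm{Aff}(\C)$-character varieties of the punctured sphere through the monodromy of Lauricella's connection. We determine, in every dimension at least three, the irreducible hyperplane arrangements that carry a connection of the same kind with equal exponents. They are the mirror arrangements of finite complex reflection groups. In dimension three, this answers a question asked by Hirzebruch in 1985: if each of $3n$ lines in $\Pd$ meets the others in exactly $n+1$ points, then these lines are the mirrors of a finite complex reflection group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about the logarithmic connections
\[
\nabla^a=d-a\sum_{H\in\A}P_H\,\frac{d\ell_H}{\ell_H},\qquad a\in\C,
\]
where $\A$ is a finite set of hyperplanes $H=\{\ell_H=0\}$ in a Hermitian vector space and $P_H$ is the orthogonal projector with kernel $H$. They are flat when $\A$ is the set of mirrors of a finite complex reflection group. We prove the converse for irreducible arrangements in dimension at least three.

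For the hyperplanes $t_i=t_j$, one obtains Lauricella's system $F_D$ with equal exponents. Cousin and Moussard \cite{CM} identify its monodromy with the braid group action on $\mathrm{Aff}(\C)$-character varieties. They show that the exceptional finite orbits for five and six punctures come from two such connections, whose monodromy groups are the reflection groups $G_{25}$ and $G_{32}$. The classification of finite orbits in rank two has since been completed \cite{LLL,BM}, on the basis of \cite{LiT}. Here we follow the other theme of \cite{CM}, the relation between these connections and reflection groups, and ask whether any other arrangement gives a system of this kind.

The question goes back to the search for ball quotients beyond those of Deligne and Mostow \cite{DM}. Hirzebruch observed that the line arrangements attached to reflection groups, on which the constructions of \cite{BHH} rest, consist of $3n$ lines, each meeting the others in $n+1$ points. He asked whether this numerical property characterizes them \cite{Hir}. Couwenhoven, Heckman and Looijenga \cite{CHL} developed the Deligne--Mostow theory for all flat connections of the above form, with arbitrary exponents, under the name of Dunkl systems. Panov showed that Hirzebruch's property produces such a connection \cite{Pan1}, and he answered Hirzebruch's question for real arrangements \cite{Pan2}. To our knowledge, the complex case has remained open.

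The proof goes as follows. We first show that the arrangement is infinitesimally rigid (Section~\ref{secrig}). As a result, the traces of the monodromy are Laurent polynomials in a root of $e^{2\pi ia}$, as they are in \cite{CM}. The eigenvalues of the connection form are logarithmic differentials of algebraic functions, and these functions fill $\Pd$ with real triangles whose sides lie on the arrangement. Next, we study the rank two system attached to a point where at least three lines meet (Section~\ref{seclocal}). Its monodromy is that of a surface made of regular ideal polygons. This attaches a positive measure on the circle to each line through the point, and a rotation that preserves the measure preserves the lines through the point. The triangles give relations between the measures found along a fixed line (Section~\ref{secline}). A count of lengths then shows that these measures have a common rotation, which is the desired reflection (Section~\ref{secrefl}). The classification follows in Section~\ref{secappli}.

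Several tools are borrowed. Proposition~\ref{propdunkl} is due to Langer and Panov \cite{Lan,Pan1}, and its proof by tight frames follows de Borbon and Panov \cite{dBP2}. The multiplication of vector fields and its generating function come from the theory of Frobenius manifolds \cite{Dub,Her}. For reflection groups, the resulting finite map is of the Lyashko--Looijenga type used by Bessis \cite{Bes}. Pencils of connections with periodic monodromy were studied by Etingof and Varchenko \cite{EV}, and the passage from a quadratic differential to cross-ratios of solutions is that of \cite{GMN}. Finally, we do not treat unequal exponents, and the restriction on the dimension is necessary, since in dimension two the connections $\nabla^a$ have moduli \cite{dBP1}.

\section{Statement of the main results}

\subsection{Preliminaries: arrangements and reflection groups}

An \emph{arrangement} is a finite set $\A$ of linear hyperplanes of $\C^d$. It is a \emph{reflection arrangement} if it is the set of mirrors of a finite group generated by complex reflections. We refer to \cite{ST,LT} for these groups. The letter $L$ always denotes the intersection of two distinct hyperplanes of $\A$, and $k_L$ is the number of hyperplanes of $\A$ that contain $L$.

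When $d=3$, we view the $H\in\A$ as \emph{lines} and the $L$ as \emph{points} of $\Pd$. A point is \emph{double} if $k_L=2$ and \emph{multiple} if $k_L\geq3$.

\begin{definition}
A \emph{Hirzebruch arrangement} is a set of $3n$ lines of $\Pd$, with $n\geq1$, each of which meets the others in exactly $n+1$ points.
\end{definition}

On each line $H$ of such an arrangement we have $\sum_{L\subset H}(k_L-1)=3n-1$. Hence
\begin{equation}\label{eqcount}
\sum_{L\subset H}k_L=4n,\qquad \sum_{L\subset H}(4-k_L)=4.
\end{equation}

\subsection{Description of the connection}

Fix a Hermitian inner product on $\C^d$. Let $b_H$ be a unit vector normal to $H$, and put $\ell_H=\langle\cdot,b_H\rangle$. Let $P_H$ and $P_L$ be the orthogonal projectors with kernels $H$ and $L$. Set
\[
\Omega=\sum_HP_H\frac{d\ell_H}{\ell_H},\qquad S_L=\sum_{H\supset L}P_H.
\]
A connection $d-\sum A_H\,d\ell_H/\ell_H$ is flat if and only if, for each $L$, the sum $\sum_{H\supset L}A_H$ commutes with each of its terms (see \cite[\S2]{CHL}). So $\nabla^a=d-a\Omega$ is flat for all $a$ exactly when
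\begin{equation}\label{eqdunkl}
S_L=\tfrac12k_LP_L\quad\text{for all }L.
\end{equation}
We then say that $\A$ is a \emph{Dunkl arrangement}. It is \emph{irreducible} if the $P_H$ have no common nontrivial invariant subspace.

\begin{proposition}\label{propdunkl}
Let $\A$ be a set of at least two lines of $\Pd$, and put $n=|\A|/3$.
\begin{enumerate}
\item If $k_L<2n$ for all $L$, then $\sum_Lk_L\geq3n(n+1)$. In case of equality, $\A$ is an irreducible Dunkl arrangement for some inner product.
\item $\A$ is an irreducible Dunkl arrangement for some inner product if and only if it is a Hirzebruch arrangement with $n\geq2$. In this case $\sum_HP_H=n\,\Id$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The hypothesis means that $\A$ is stable for $\mathrm{SL}_3(\C)$. By the Kempf--Ness theorem \cite{KN}, there is an inner product with $\sum P_H=n\,\Id$. Since $S_L$ has rank $2$ and trace $k_L$, and since $\sum k_L(k_L-1)=3n(3n-1)$,
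\[
3n^2=3n+\sum_L(\tr S_L^2-k_L)\geq3n+\tfrac12\Big(3n(3n-1)-\sum_Lk_L\Big).
\]
This is the stated inequality, and equality means \eqref{eqdunkl}. In a reducible arrangement, all lines but at most one would be concurrent, which is excluded.

(2) In a Hirzebruch arrangement, a line that misses $L$ shows that $k_L\leq n+1$. So (1) applies when $n\geq2$. Conversely, \eqref{eqdunkl} implies that $\sum P_H$ commutes with each $P_H$, hence equals $n\,\Id$. Taking the trace against $P_H$ gives $\sum_{L\subset H}(k_L/2-1)=n-1$. As $\sum_{L\subset H}(k_L-1)=3n-1$, there are $n+1$ points on $H$. Irreducibility excludes $n=1$.
\end{proof}

\subsection{Main statements}

\begin{theorem}\label{thhir}
Every Hirzebruch arrangement is a reflection arrangement. Up to projective transformations, the complete list is given in Table~\ref{tablist}.
\end{theorem}

\begin{table}[ht]
\begin{center}
\begin{tabular}{|c|c|c|}
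\hline Arrangement & Group & $n$\\
\hline Triangle & $(\Z/2\Z)^3$ & $1$\\
Ceva & $G(m,m,3)$, $m\geq2$ & $m$\\
Extended Ceva & $G(m,1,3)$, $m\geq2$ & $m+1$\\
Icosahedral & $G_{23}$ & $5$\\
Klein & $G_{24}$ & $7$\\
Hesse & $G_{25}$ & $4$\\
Extended Hesse & $G_{26}$ & $7$\\
Valentiner & $G_{27}$ & $15$\\
\hline
\end{tabular}
\vspace{1ex}\caption{The Hirzebruch arrangements.}\label{tablist}
\end{center}
\end{table}

The same conclusion holds in all higher dimensions.

\begin{theorem}\label{thdim}
For $d\geq3$, every irreducible Dunkl arrangement in $\C^d$ is a reflection arrangement.
\end{theorem}

Together with Proposition~\ref{propdunkl}, Theorem~\ref{thhir} settles the equality case of the Miyaoka--Yau inequality for line arrangements proved in \cite{Lan,Pan1}.

\begin{corollary}
Consider $s\geq2$ lines of $\Pd$ such that $k_L<2s/3$ for all $L$. Then $\sum_Lk_L=s^2/3+s$ if and only if they are the mirrors of an irreducible finite complex reflection group.
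\end{corollary}

Both theorems will be derived from the next one, whose proof occupies Sections~\ref{secrig} to~\ref{secrefl}. In these sections $\A$ is as in its statement.

\begin{theorem}\label{thkey}
Let $\A$ be an irreducible Dunkl arrangement of $3n$ lines. Every $H\in\A$ is the mirror of a unitary reflection of finite order that preserves $\A$.
\end{theorem}

\section{Rigidity and its consequences}\label{secrig}

\subsection{Infinitesimal rigidity}

\begin{lemma}\label{lemrig}
Let $v_H\in H$ for each $H\in\A$, and let $B_H$ be the endomorphism $\ell_H(\cdot)v_H$. The following conditions are equivalent, and they imply that all the $v_H$ vanish.
\begin{enumerate}
\item For each $L$, the image of $\sum_{H\supset L}B_H$ lies in $L$.
\item We have $\sum_HB_H=0$ and, for each $L$, the orthogonal projection $v_H^L$ of $v_H$ on $L$ is a linear function of $b_H$, for $H\supset L$.
\end{enumerate}
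\end{lemma}

\begin{proof}
Write $\sum_{H\supset L}B_H=B'_L+B''_L$, with images in $L$ and in $L^\perp$. We use Hilbert--Schmidt norms. By \eqref{eqdunkl}, the number
\[
\epsilon_L=\tfrac12k_L\sum_{H\supset L}\|v_H^L\|^2-\|B'_L\|^2
\]
is nonnegative, and it vanishes exactly when $v^L_H$ is linear in $b_H$. The identity $\sum_{L\subset H}(S_L-P_H)=n\,\Id-P_H$, evaluated on $v_H$, gives with \eqref{eqcount} that $\sum_{L\subset H}\frac12k_L\|v_H^L\|^2=n\|v_H\|^2$. Therefore
\[
\Big\|\sum_HB_H\Big\|^2=\sum_L\|B'_L+B''_L\|^2-n\sum_H\|v_H\|^2=\sum_L\|B''_L\|^2-\sum_L\epsilon_L.
\]
The equivalence follows.

Assume (1) and (2). For all $t$, the sum $\sum_{H\supset L}(P_H+tB_H)$ is $k_L/2$ times a projector with kernel $L$, whose image contains the vectors $b_H+tv_H$. So the residues $P_H+tB_H$ define a flat connection for all $t$, and so do the $B_H$. For $x$ outside $\A$, the commutative product
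\[
\xi*\xi'=\sum_H\frac{\ell_H(\xi)\ell_H(\xi')}{\ell_H(x)}\,v_H
\]
on $\C^3$ is thus associative. All multiplications have trace zero, so it is nilpotent. As $x*\xi=\sum B_H\xi=0$, it descends to $\C^3/\C x$. A commutative nilpotent algebra of dimension two has zero product or has a basis $(\xi_0,\xi_0^2)$. Hence $\det(x,\xi,\xi*\xi)$ is the cube of a linear form in $\xi$.

Suppose that $\A'=\{H\mid v_H\neq0\}$ is not empty. We get
\[
\det(x,\xi,\xi*\xi)\prod_{H\in\A'}\ell_H(x)=g(x)\,\omega_x(\xi)^3,
\]
where $g$ is a polynomial and $\omega$ is a $1$-form with coprime coefficients, homogeneous of degree $s\leq|\A'|/3$, such that $\omega_x(x)=0$. At a general point of $H\in\A'$, the left side is a nonzero multiple of $\ell_H(\xi)^3$. So $\omega$ defines a foliation of degree $s-1$ on $\Pd$ for which the lines of $\A'$ are invariant. Invariant lines lie in the inflection curve, which has degree $3(s-1)$ unless the foliation is a pencil of lines \cite{Per}. Thus the lines of $\A'$ pass through a common point. Each $H\in\A'$ contains at least two other points $L$, and at these (1) gives $v_H\in L$. So $v_H=0$, a contradiction.
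\end{proof}

A first order deformation $b_H+tv_H$ preserves the incidences of $\A$ when the linearity condition of (2) holds. It is orthogonal to the deformations induced by $\GL_3(\C)$ when $\sum B_H=0$. So we have the following.

\begin{corollary}\label{corrig}
Every first order deformation of $\A$ that preserves incidences is trivial. Consequently, every nearby arrangement with these incidences is the image of $\A$ by a linear map close to the identity.
\end{corollary}

\subsection{The monodromy}

From now on we use the notation
\[
\beta=1-a,\qquad \tau^s=e^{-i\beta s}\quad(s\in\R).
\]
Let $\K$ be the field of quotients of finite sums $\sum c_s\tau^s$. A nonzero $F\in\K$ has a lowest term $c\tau^s$, and we write $F\sim c\tau^s$. It also has a highest term. For real $\beta$, complex conjugation exchanges lowest and highest terms. Finite sums are almost periodic, so an element of $\K$ that has a finite limit when $\beta\to+\infty$ through generic real values is constant.

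Let $\rho_a$ be the monodromy of $\nabla^a$.

\begin{proposition}\label{propmon}
For every loop $\gamma$, the function $\tr\rho_a(\gamma)$ belongs to $\K$. For real $a$, it is the complex conjugate of $\tr\rho_a(\gamma^{-1})$.
\end{proposition}

\begin{proof}
Let $(A_H)$ be rank one projectors, close to $(P_H)$, that satisfy the flatness condition. We claim that $(A_H)$ is conjugate to $(P_H)$. The sum $\sum_{H\supset L}A_H$ has a simple eigenvalue close to $0$. Its eigenline is preserved, hence killed, by each $A_H$ with $H\supset L$. By Corollary~\ref{corrig} we may assume that $\ker A_H=H$. On $\C^3/L$ the sum is the scalar $k_L/2$: for $k_L\geq3$ this is Schur's lemma, and for $k_L=2$ the two projectors are distinct and commute. So the $B_H=A_H-P_H$ satisfy Lemma~\ref{lemrig}(1), and the claim follows.

Every representation close to the trivial one is the monodromy of a connection $d-\sum A_H\,d\ell_H/\ell_H$ with small residues, which depend holomorphically on it. Indeed, consider its logarithmic extension with small residues \cite{Del} to a smooth compactification with normal crossing boundary. The underlying bundle is a small deformation of the trivial bundle on a rational variety, so it is trivial.

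Now consider the algebraic set of representations in which all meridians have the same determinant and differ from the identity by a matrix of rank at most one. By the above, for small $a\neq0$, a neighbourhood of $\rho_a$ in this set consists of conjugates of representations $\rho_{a'}$. So the characters of the $\rho_a$ lie on an algebraic curve, and $\tr\rho_a(\gamma)$ is algebraic over $\C(e^{2\pi ia})$. Being entire, it is a Laurent polynomial in a root of $e^{2\pi ia}$.

The inverse adjoint of $\rho_{\bar a}$ lies in the same algebraic set, has the same determinant as $\rho_a$, and agrees with $\rho_a$ to first order at $a=0$. So it is conjugate to $\rho_a$ for small $a$. The second assertion follows by analytic continuation.
\end{proof}

We view $\nabla^a$ as a torsion free connection on the tangent bundle of $\C^3$. For generic $a$, its flat covectors are the differentials of homogeneous functions, the \emph{flat functions}. They form an irreducible local system $V$. Each meridian determines a rank one projector $p$ of $V$, onto its nontrivial eigenline. Since the monodromy algebra contains these projectors, $V$ is defined over $\K$. For real $\beta$, Proposition~\ref{propmon} gives
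\begin{equation}\label{eqherm}
\overline{\tr(p_1p_2p_3)}=\tr(p_3p_2p_1).
\end{equation}
If $e$ spans the image of $p$, we write $p=e^*(\cdot)e$.

\subsection{The spectral cover}

Let $X$ be the blow-up of $\Pd$ at all the points $L$, with exceptional curves $E_L$. We keep the name $H$ for strict transforms, and $D$ is the union of the $H$ and the $E_L$. Let $\hat X\to X$ be the pull-back of $\C^3\setminus\{0\}\to\Pd$. On $\hat X$, the form $\Omega$ is logarithmic, with residues $P_H$ and $S_L$.

Let $\T$ be the bundle on $X$ of $\C^*$-invariant logarithmic vector fields on $\hat X$. A $\C^3$-valued function is a logarithmic field when, along each component of $D$, it is killed by the residue. Since $\Omega\wedge\Omega=0$, the formula $\xi\cdot\xi'=\Omega(\xi)\xi'$ therefore defines a commutative and associative product on $\T$. Its unit is the Euler field divided by $n$. The spectrum $\Sigma$ of $\T$ is a triple cover of $X$, whose points are the eigenforms $\eta_1,\eta_2,\eta_3$ of $\Omega$. At a corner $H\cap E_L$, their residues along $(H,E_L)$ are
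\begin{equation}\label{eqres}
(1,k_L/2),\qquad(0,k_L/2),\qquad(0,0).
\end{equation}
So $\Sigma$ is \'etale over the corners, and it is reduced. Where the $\eta_i$ are distinct they are linearly independent, and they are closed because $d\Omega=0$.

\begin{proposition}\label{propu}
For some integer $N\geq1$, there are local primitives $\varphi_i$ of the $\eta_i$ such that the $u_i=e^{N\varphi_i}$ are the three branches of a continuous function on $\Sigma\times_X\hat X$.
\end{proposition}

\begin{proof}
The normal bundles $\mathcal O(-n)$ of the curves $H$ have no sections. So $H^1(X,T_X(-\log D))$ is the space of first order motions of the points $L$ that preserve their alignments, modulo projective transformations. It vanishes by Corollary~\ref{corrig}. As $\T$ is an extension of $T_X(-\log D)$ by $\mathcal O_X$, we get $H^1(\Sigma,\mathcal O)=0$. By the exponential sequence, $H_1(\Sigma,\Z)$ is finite.

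Near a point of $\Sigma$, let $z_j=0$ be the branches of $D$ and $r_j$ the residues of the tautological form $\eta$. The form $\eta-\sum r_j\,dz_j/z_j$ has holomorphic coefficients, since $\Sigma$ is \'etale over the general point of each branch. It has a continuous local primitive (compare \cite[Ch.~3]{Her}). To see this, integrate it on a resolution, with the value $0$ over the given point. The result descends, because its two pull-backs to the fibre square of the resolution have the same differential.

The $2r_j$ are integers, and the period of $\eta$ along the $\C^*$-orbits is $2\pi in$. So the functions $\exp(2\int\eta)$ are defined locally over $\Sigma$, up to constant factors. These factors define a character of the finite group $H_1(\Sigma,\Z)$, and a power of it is trivial.
\end{proof}

The $u_i$ are homogeneous of degree $nN$. By \eqref{eqres}, the number of vanishing $u_i$ is $0$ outside $\A$, $1$ at the smooth points of $\A$, and $2$ at the points $L$. So
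\[
u=\{u_1,u_2,u_3\}\colon\C^3\to\mathrm{Sym}^3\C
\]
is a finite polynomial map. It is \'etale over the triples of distinct nonzero numbers. We put $\alpha_i=\operatorname{Im}\varphi_i$.

\subsection{Graphs and triangles}\label{subsectri}

On $E_L$, let $\eta_1,\eta_2$ be the two forms with nonzero residue. Then $q_L=(\eta_1-\eta_2)^2$ is a quadratic differential on $E_L$, with a double pole at each $H\cap E_L$. At a zero of $q_L$ two sheets of $\Sigma$ meet, so $u_1=u_2$. It follows that the complement of
\[
\Gamma_L=\{|u_1/u_2|=1\}\subset E_L
\]
consists of one disc around each pole. These \emph{cells} are half-cylinders of perimeter $2\pi$ for the metric $|q_L|$. If $L$ is multiple, $\Gamma_L$ is a connected graph. Its vertices, which we call \emph{nodes}, are the zeros of $q_L$. A zero of order $m-2$ is a node of valence $m\geq3$, and its \emph{weight} is
\[
c=2\cos(\pi/m)\in[1,2).
\]
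The boundary of the cell of $H$, in which $|u_1|<|u_2|$, is a circle with coordinate $\alpha_1-\alpha_2\in\R/2\pi\Z$.

\begin{definition}
The \emph{link} $\mu_{H,L}$ is the measure on this circle that has an atom at each node, with mass the weight of the node. If $L$ is double, $\mu_{H,L}=0$.
\end{definition}

In the same way, on $H$, let $\eta_2,\eta_3$ be the forms with zero residue. The differential $(\eta_2-\eta_3)^2$ defines a connected graph $\Gamma_H=\{|u_2/u_3|=1\}$. It has one cell for each point $L\subset H$, of perimeter $\pi k_L$.

Let $x$ be a point outside $\A$ where the $u_i$ have distinct arguments. The octant obtained by multiplying the $u_i(x)$ by nonnegative numbers lifts under $u$. Its image in $\Pd$ is the \emph{triangle} through $x$, on which the $\alpha_i$ are constant. The side $u_i=0$ lies on a line $H_i$ of $\A$, and the vertex $u_i=u_j=0$ is a point $L_{ij}$. In $X$, this vertex becomes an arc of $E_{L_{ij}}$. It runs from $H_i$ to $H_j$ and crosses $\Gamma_{L_{ij}}$ once, inside an edge.

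The \emph{tube} around $H$ is the set of points near $H$ where $|u_2|=|u_3|$ and where $|u_1/u_2|$ is a fixed small number. It is a circle bundle over $\Gamma_H$.

\begin{lemma}\label{lemarc}
Let $f$ be a node of $\Gamma_H$ of valence $m$. Through a general point of the tube over $f$ there is an arc from $f$ to a node $f^*$, of valence $m$, of some graph $\Gamma_{L^*}$. It matches the edges and the cells at $f$ with those at $f^*$. The triangles through nearby points of the tube over an edge at $f$ cross the matching edge at $f^*$, at the same distance from the node. Those over the two edges that bound a cell reach the line of the matching cell along homotopic paths.
\end{lemma}

\begin{proof}
Use the functions $y=u_1/\sqrt{u_2u_3}$ and $\sigma=\log^2(u_2/u_3)$. Let $y$ run over a general ray from $0$ to $\infty$, and let $\sigma$ be small. In this region $u$ is ramified only over $\sigma=0$ and over the two ends of the ray. A finite map between smooth surface germs that is \'etale outside the axes has the form $(z_1,z_2)\mapsto(z_1^{m_1},z_2^{m_2})$. So the component through $f$ is the product of an arc and a disc, with $\sigma=z^m$ on the disc. At $y=\infty$ the disc lies in some $E_{L^*}$. The $m$ rays $\sigma\leq0$ give the edges at both ends. Over the sector between two such rays, the smaller of $u_2,u_3$ can be scaled to zero without meeting the ramification. This gives the homotopy.
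\end{proof}

\section{Case of concurrent lines}\label{seclocal}

In this section $L$ is a multiple point, $k=k_L$ and $q=q_L$. Near $L$, for generic $a$, the system $V$ is the sum of a line fixed by the meridians of the $H\supset L$ and of a plane $V_L$. Taking leading terms along $E_L$ identifies $V_L$, up to a scalar factor, with the flat functions of $d-a\sum_{H\supset L}P_H\,d\ell_H/\ell_H$ on $\C^3/L$. After multiplication by $\prod_{H\supset L}\ell_H^{a/2}$, these are homogeneous of degree one. In an affine coordinate $z$ on $E_L$, they become the solutions of an equation
\begin{equation}\label{eqode}
y''+Q_\beta\,y=0.
\end{equation}
Its only singular points are the $k$ points $z_H=H\cap E_L$, with exponents $(1\pm\beta)/2$.

To find the form of $Q_\beta$, write $\partial_z\cdot\partial_z=R_1\partial_z+R_0\mathcal E$, where $\mathcal E$ is the Euler field of $\C^3/L$. The flat functions satisfy $F''+aR_1F'+a(1-ak/2)R_0F=0$, and $q=R_1^2+2kR_0$. So $Q_\beta$ is a polynomial in $a$, with no constant term and with leading term $-a^2q/4$.

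Suppose that a solution is an eigenvector of the whole monodromy. Let it have exponent $(1+\beta)/2$ at $s$ of the points $z_H$, and $s'$ zeros elsewhere. The residue theorem gives
\begin{equation}\label{eqfuchs}
k/2+\beta(s-k/2)+s'=1.
\end{equation}

\subsection{The accessory parameters}

\begin{proposition}\label{propunif}
For $\beta=0$, equation \eqref{eqode} uniformizes the punctured sphere $E_L\setminus\{z_H\}$. For all $\beta$, we have $Q_\beta=(1-\beta^2)q/4$.
\end{proposition}

\begin{proof}
By Proposition~\ref{propmon}, the monodromy has real traces for real $\beta$. By \eqref{eqfuchs}, it is irreducible for $0\leq\beta<1$, except possibly for $\beta=1-2/k$, where $s=s'=0$. So there is a real analytic family $(h_\beta)_{0\leq\beta\leq1}$ of nonzero invariant Hermitian forms. The $P_H$ are self-adjoint for $h_1$, so we may take $h_1$ positive definite.

Let $\Lambda_\beta$ be the value of $h_\beta$ on a basis of solutions with Wronskian $1$. It is single valued, and where it does not vanish, the metric $\Lambda_\beta^{-2}|dz|^2$ has curvature $4\det h_\beta$. Near $z_H=0$, for $0<\beta\leq1$,
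\[
\Lambda_\beta=|z|^{1-\beta}\big(A\,|y_-|^2+B\,|z|^{2\beta}|y_+|^2\big),
\]
where $y_\pm$ are holomorphic and equal to $1$ at the origin. All these terms are continuous up to $\beta=1$, because $Q_\beta$ is divisible by $1-\beta$.

The set of $\beta\in(0,1]$ for which $\Lambda_\beta$ and all the coefficients $A$ are positive is therefore open, and it contains $1$. It is also closed. Indeed, at a limit value we have $\Lambda_\beta\geq0$. If $\det h_\beta\neq0$, then $A\neq0$, and $\Lambda_\beta$ has no zero because the ratio of two solutions is an open map. If $\det h_\beta=0$, then $\Lambda_\beta=|y|^2$ for an eigenvector $y$ of the monodromy, and $s=s'=0$ gives positivity. So we have a metric with cone angles $2\pi\beta$ for every $\beta\in(0,1]$. By Gauss--Bonnet, $\det h_\beta<0$ for small $\beta$.

At $\beta=0$ the monodromy is irreducible, so $\det h_0<0$ and $\Lambda_0>0$. The ratio of two solutions then takes its values in a disc, and near each puncture it is a M\"obius transform of $\log z+O(1)$. The induced hyperbolic metric is complete. This is the first assertion.

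The double poles of $Q_\beta$ have coefficient $(1-\beta^2)/4$. So $\partial_\beta Q_\beta|_{\beta=0}$ has at most simple poles, and it is a cusp form of weight four. Its period class is the derivative of the monodromy, which is real. By the Eichler--Shimura isomorphism \cite[\S8.2]{Shi}, the form is zero. Thus $Q_\beta$ is an even quadratic polynomial in $\beta$, with leading coefficient $-q/4$, that vanishes at $\beta=1$.
\end{proof}

\subsection{Regular polygons}

We work on the universal cover of the punctured sphere. Each cell $C$ determines a line of solutions, those with exponent $(1+\beta)/2$ at its centre. In $V_L$, this is the image of the projector $p$ of its meridian.

Let $x$ be a point of an edge between two cells $C$ and $C'$. Going from $x$ along $\partial C$ in the positive direction, we reach a node of weight $c$ at a distance $\delta$. Let $C''$ be the neighbour of $C$ beyond this node.

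\begin{definition}
A pair $(e,e')$ is \emph{adapted at $x$} if $e$, $e'$ and $e'-c\tau^\delta e$ span the lines of $C$, $C'$ and $C''$ respectively.
\end{definition}

Put $w=\varphi_1-\varphi_2$, with $\operatorname{Re}w<0$ on $C$. Let $y_C$ and $y_{C'}$ be the solutions that are equivalent to $q^{-1/4}e^{\beta(w-w(x))/2}$ and to $q^{-1/4}e^{-\beta(w-w(x))/2}$ at the centres of $C$ and $C'$ respectively.

\begin{proposition}\label{proppoly}
The following hold for generic $\beta$.
\begin{enumerate}
\item The lines of the $m$ cells around a node of weight $c$ are spanned, in cyclic order, by vectors such that
\begin{equation}\label{eqpoly}
v_{j-1}+v_{j+1}=c\,v_j,\qquad v_{j+m}=-v_j.
\end{equation}
These lines are pairwise distinct.
\item The pair $(y_C,\kappa\,y_{C'})$ is adapted for a function $\kappa(\beta)$ that has a limit of modulus one when $\beta\to+\infty$.
\item If $(e,e')$ is adapted at $x$, so is $(e',-e)$.
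\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{propunif}, $Y=q^{1/4}y$ satisfies $Y_{ww}=(\beta^2/4+U)Y$, where $U$ does not depend on $\beta$. We have $U=O(e^{\operatorname{Re}w})$ at the centre of $C$, and $U=O(|w-w_0|^{-2})$ at a node $w_0$. Apply the Liouville--Green estimate \cite[Ch.~6]{Olv} on the half-line $w_0+\R_{<0}$, for large positive $\beta$. At $w=w_0-R/\beta$, the solution equivalent to $e^{\beta(w-w_0)/2}$ and its derivative agree with this exponential and its derivative, with a relative error $O(1/R+1/\beta)$.

Rescale $z$ by $\beta^{2/m}$ at the node. Up to a constant in $z$, the equation converges to $y''=z^{m-2}y$. By the estimate, the solutions of the $m$ cells, normalized at $w_0$ and multiplied by a common power of $\beta$, converge to the solutions that decay in the $m$ sectors, with their standard normalization. The rotation $z\mapsto e^{2\pi i/m}z$ permutes these cyclically, up to factors of modulus one. It acts on the space of solutions with eigenvalues $1$ and $e^{2\pi i/m}$, and adjacent decaying solutions are independent. So, up to factors of modulus one, the limits satisfy \eqref{eqpoly} and span distinct lines.

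The cross-ratios of the lines of cells belong to $\K$. Those around a node converge, so they are constant. This proves (1). At the node at distance $\delta$ from $x$, the normalized solutions are $\tau^{\delta/2}y_C$ and $\tau^{-\delta/2}y_{C'}$. This proves (2).

In the same way, some pair $(y_{C'},\kappa'y_C)$ is adapted. The product $\kappa\kappa'$ is a cross-ratio times a monomial, so it lies in $\K$. By (2) it is a constant of modulus one. At $\beta=0$, the lines of the cells are the cusps of the uniformizing group. The cusp of $C''$, and that of the cell defined in the same way from $C'$, lie on opposite sides of the geodesic from $C$ to $C'$. Hence $\kappa\kappa'<0$. So $\kappa\kappa'=-1$, which is (3).
\end{proof}

Fix $e$ and move $x$ along $\partial C$ in the positive direction. When $x$ advances by $s$ inside an edge, the adapted vector $e'$ is multiplied by $\tau^{-s}$. When $x$ passes a node, (1) and (3) show that $e'$ is replaced by $e'-ce$. So, if the line of $C$ is put at infinity, the successive neighbours of $C$ are points of an affine line whose differences are $-c\tau^s$, where $s$ is the position of the node between them. The meridian of $C$ acts on this affine line with ratio $\tau^{\pm2\pi}$, and its fixed point is $\ker e^*$. If $\mu$ is the link of $C$, we conclude that
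\begin{equation}\label{eqseries}
e^*(e')=\sum_{s>0}\mu(\{x+s\})\,\tau^s=-\sum_{s<0}\mu(\{x+s\})\,\tau^s.
\end{equation}
These two geometric series are the two expansions of one element of $\K$. By (3), the projectors of two adjacent cells satisfy
\begin{equation}\label{eqneg}
\tr(pp')\sim-cc'\tau^{\theta},
\end{equation}
where $\theta$ is the length of their common edge and $c,c'$ are the weights of its ends.

\subsection{Links and rotations}

A finite positive measure on $\R/2\pi\Z$ is \emph{balanced} if $\int e^{is}d\mu(s)=0$.

\begin{proposition}\label{proprot}
Each link $\mu_{H,L}$ is balanced. If it is invariant under the rotation of order $r\geq2$, then the unitary reflections of order $r$ with mirror $H$ permute the lines of $\A$ through $L$.
\end{proposition}

\begin{proof}
Proposition~\ref{proppoly} gives an explicit configuration of points in the projective line. It is defined for every $\beta$, and the points around a node are always distinct. For generic $\beta$, it is mapped to the lines of the cells by a M\"obius transformation.

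We claim that this transformation does not degenerate at any $\beta_0>0$. Otherwise, one solution $y$ would span at $\beta_0$ the lines of all the cells around each node, with at most one exception per node. It would be an eigenvector of the monodromy, with exponent $(1+\beta_0)/2$ on at least one side of each edge. All cells have the same perimeter, so $s\geq k/2$ in \eqref{eqfuchs}. This is impossible since $k\geq3$.

At a positive integer $\beta=l$, the projective monodromy around $z_H$ is therefore conjugate to the translation by $\int e^{-ils}d\mu_{H,L}(s)$. For $l=1$ the connection is trivial, so the link is balanced.

If the link is invariant, there is no logarithmic solution at $z_H$ for $l\notin r\Z$. Choose a projective coordinate centred at $z_H$ in which $q=z^{-2}(1+\sum_{l\geq2}q_lz^l)$. Suppose that $q_l\neq0$ for some $l\notin r\Z$, and take the least such $l$. At $\beta=l$, the obstruction in the Frobenius recursion is $(1-l^2)q_l/4\neq0$, a contradiction. So $z\mapsto e^{2\pi i/r}z$ preserves $q$, and it permutes the poles of $q$. By Kempf--Ness, the condition $S_L=\frac k2P_L$ determines the inner product on $\C^3/L$ up to a scalar. So this rotation is unitary.
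\end{proof}

\begin{corollary}\label{cortriple}
If $k_L=3$, each link at $L$ is invariant under the half-turn.
\end{corollary}

\begin{proof}
By Euler's formula, $\Gamma_L$ has at most three edges. So the three links have at most six atoms in all. Being balanced, each has exactly two, which are antipodal and of equal mass.
\end{proof}

\section{Constraints on the links along a line}\label{secline}

\subsection{The three reflections of a triangle}

The sides of a triangle determine three projectors $p_1,p_2,p_3$ of $V$. If $e_i$ spans the image of $p_i$, we put $g_{ij}=e_i^*(e_j)$. When the vertex $L_{ij}$ is double, the two meridians commute and $g_{ij}=g_{ji}=0$. When it is multiple, it makes sense to say that $(e_i,e_j)$ is adapted, at the point where the triangle crosses $\Gamma_{L_{ij}}$.

\begin{lemma}\label{lemtri}
Suppose that the three vertices are multiple and that $(e_1,e_2)$ and $(e_1,e_3)$ are adapted. Then $(e_3,\zeta e_2)$ is adapted for a constant $\zeta$ of modulus one.
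\end{lemma}

\begin{proof}
Such a $\zeta$ exists in $\K$. Along the side $H_i$, the image of $p_i$ is spanned by a flat function
\[
F_i=\ell_{H_i}\,e^{(\beta-1)\varphi_i}\,\big(1+O(\ell_{H_i})\big).
\]
Choose the additive constant in $\varphi_i$ so that $\varphi_i=\frac1N\log|u_i|$ on the triangle. At $L_{ij}$, take the leading terms of $F_i$ and $F_j$ and divide them by $e^{(\beta-1)(\varphi_i+\varphi_j)/2}$. We get the solutions $y_C$ and $y_{C'}$, up to factors that do not depend on $\beta$. By Proposition~\ref{proppoly}(2), $(F_i,\kappa_{ij}F_j)$ is adapted for a function $\kappa_{ij}$ that has a nonzero limit when $\beta\to+\infty$. So $\zeta=\kappa_{13}\kappa_{32}/\kappa_{12}$ is constant.

Let $G_{ij}$ be the series \eqref{eqseries} for the cell of $H_i$ at $L_{ij}$, and let $c_{ij}$ be its lowest coefficient. The highest coefficient of $G_{ji}$ is $-c_{ij}$. By Proposition~\ref{proppoly}(3),
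\[
\tr(p_1p_2p_3)=\zeta\,G_{12}G_{23}G_{31},\qquad \tr(p_3p_2p_1)=-\zeta^{-1}G_{21}G_{32}G_{13}.
\]
Comparing the lowest coefficient of the first with the highest coefficient of the second, \eqref{eqherm} gives $\bar\zeta=\zeta^{-1}$.
\end{proof}

\subsection{Constraints at a node}

From now on we fix $H\in\A$ and write $\mu_L=\mu_{H,L}$. A cell of $\Gamma_H$ is called double or multiple like its centre. An edge is \emph{inner} if it has multiple cells on both sides.

Over the cell of $L$, let $u_1$ vanish on $H$ and let $u_2$ vanish at $L$. The coordinate $\alpha_1-\alpha_2\in\R/2\pi\Z$ extends from the corner $H\cap E_L$ to the tube. So each fibre of the tube over the boundary of this cell carries the measure $\mu_L$. Over an edge we have two measures, which are fixed in the coordinates $\alpha_1-\alpha_2$ and $\alpha_1-\alpha_3$ respectively. As we move along the edge, they slide past each other at unit speed. Over a node of valence $m$ we have $m$ measures $\mu_j$, indexed cyclically.

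\begin{lemma}\label{lemnode}
At a node of weight $c$, there are constants $\zeta_j$ of modulus one such that the measures $\zeta_j\mu_j$ satisfy the relations \eqref{eqpoly}. At most one of the $m$ cells at a node is double.
\end{lemma}

\begin{proof}
Let $e_1$ belong to the meridian of $H$. Let $v_j$ be the vectors of Proposition~\ref{proppoly}(1) at the node $f^*$ given by Lemma~\ref{lemarc}. They belong to the second sides of the triangles that enter the $m$ cells. So $e_1^*(v_j)=0$ if and only if the $j$-th cell is double.

If this happens for two indices, it happens for all. Since $\Gamma_H$ is connected, all the points of $H$ are then double, and \eqref{eqcount} gives $n=1$. This is excluded.

The multiple cells at the node are thus consecutive. For each of them, let $e'_j$ be the vector such that $(e_1,e'_j)$ is adapted. Apply Lemma~\ref{lemtri} to triangles that tend to the node. After multiplying all the $v_j$ by a common factor, we get $v_j=\zeta_je'_j$ with constants $\zeta_j$ of modulus one. Now apply $e_1^*$ to \eqref{eqpoly} and use \eqref{eqseries}.
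\end{proof}

Consider the end of an inner edge, between the cells $j$ and $j+1$. We call it \emph{additive} if $\zeta_j=-\zeta_{j+1}$, \emph{subtractive} if $\zeta_j=\zeta_{j+1}$, and \emph{complex} otherwise.

\begin{corollary}\label{cornode}
Each node is of one of the following two types.
\begin{enumerate}
\item It has no additive end, and all its measures are proportional. We call it a \emph{root}.
\item It has no double cell, one of its ends is additive and the others are subtractive. The two measures along the additive end have disjoint supports. Each of the other measures is a combination of these two with positive coefficients.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $\tilde\mu_j=\zeta_j\mu_j$. The relations \eqref{eqpoly} give
\[
\sin(\pi/m)\,\tilde\mu_j=\sin(j\pi/m)\,\tilde\mu_1-\sin((j-1)\pi/m)\,\tilde\mu_0.
\]
If $\mu_0=0$, the node is a root. Suppose that there is no double cell. If $\zeta_0/\zeta_1$ is not real, then all ends are complex. The argument $\zeta_2$ of $c\zeta_1\mu_1-\zeta_0\mu_0$ determines the ratio of $\mu_1$ to $\mu_0$ at each atom, so the node is a root.

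Otherwise we may take the $\zeta_j$ real. They change sign, so we may assume that $\zeta_0=-1$ and $\zeta_1=1$. The formula gives all the assertions of (2) except disjointness. An atom common to $\mu_0$ and $\mu_1$ would have mass at least $2$ in $\mu_2=c\mu_1+\mu_0$, whereas all weights lie in $[1,2)$.
\end{proof}

\subsection{Constraints along an edge}

A \emph{gap} of a measure is a component of the complement of its support. Over an edge, we lift the two measures to periodic measures on $\R$.

\begin{lemma}\label{lemedge}
Consider an inner edge, between the cells of $L$ and $L'$.
\begin{enumerate}
\item If one end is additive, then $\mu_L$ and $\mu_{L'}$ have disjoint supports over every interior point of the edge.
\item Suppose that a lifted gap of $\mu_L$ and a lifted gap of $\mu_{L'}$ overlap over every point of the closed edge. Then either both ends are complex, or one is additive and the other is subtractive.
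\end{enumerate}
\end{lemma}

\begin{proof}
Take the triangle through a general point $x$ of the tube over the edge, with $H_1=H$, $L_{12}=L$ and $L_{13}=L'$. Keep $e_1$ flat, and let $(e_1,e_2)$ and $(e_1,e_3)$ be adapted. The point $x$ lies in a gap $I$ of $\mu_L$ and in a gap $I'$ of $\mu_{L'}$.

Let $f$ be the end towards which $\alpha_3-\alpha_2$ increases, and let $\delta$ be its distance from $x$. Let $\delta_0$ be the distance, in this direction, after which $I$ and $I'$ would cease to overlap. By \eqref{eqseries} and Proposition~\ref{proppoly}(3), the lowest term of $g_{31}g_{12}$ is a negative multiple of $\tau^{\delta_0}$. Put $t_j=e_j-g_{1j}e_1$, so that
\[
g_{32}=e_3^*(t_2)+g_{31}g_{12}.
\]

The rule stated after Proposition~\ref{proppoly} shows that the vectors $\tau^{\alpha_1-\alpha_j}t_j$ are flat as $x$ moves. The plane $\ker p_1$ is spanned by $t_3$ and by the line fixed by the meridians at $L'$. The form $e_3^*$ vanishes on this line, and $e_3^*(t_3)=1-g_{31}g_{13}\sim1$. So the lowest term of $\tau^{-\delta}e_3^*(t_2)$ does not depend on $x$.

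We compute this term when $x$ is close to a general point over $f$, so that $\delta<\delta_0$. By Lemmas~\ref{lemarc} and~\ref{lemtri}, $g_{32}\sim\zeta^{-1}c\,\tau^\delta$, where $c$ is the weight of $f$. In the limit, $(\zeta e_2,e_3)$ are consecutive vectors of \eqref{eqpoly}, so $\zeta$ is the ratio of the constants $\zeta_j$ at this end. Consequently, for every $x$,
\[
g_{32}=(1+A)\,g_{31}g_{12},\qquad A\sim\varepsilon\lambda\,\tau^{\delta-\delta_0},\qquad\lambda>0,
\]
where $\varepsilon=-\zeta^{-1}$ is $1$, $-1$ or not real when the end is additive, subtractive or complex respectively. The other end gives in the same way $g_{23}=(1+A')g_{21}g_{13}$, with $A'\sim\varepsilon'\lambda'\tau^{\delta'-\delta'_0}$. Hence
\[
\tr(p_2p_3)=(1+A)(1+A')\,\tr(p_1p_2)\tr(p_1p_3).
\]
By \eqref{eqneg} at the three vertices, $(1+A)(1+A')$ is zero or has a negative lowest coefficient.

Suppose that $\varepsilon=1$ and that two atoms meet over an interior point. Choose $I$ and $I'$ that begin to overlap there, in the direction of $f$. Then $1+A'\sim1$, and $1+A$ has a positive lowest coefficient. This contradiction proves (1). In the situation of (2), we have $\delta<\delta_0$ and $\delta'<\delta_0'$. So $\varepsilon\varepsilon'=-1$.
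\end{proof}

\section{Existence of the reflection}\label{secrefl}

\subsection{Measures on the circle}

In this subsection, measures are positive, nonzero and finitely supported. A measure on $\R/2\pi\Z$ is \emph{asymmetric} if no nontrivial rotation preserves it.

A \emph{factorization} of $\mu$ is an identity $\mu=\nu*g$, where $\nu$ has at least two atoms and $g$ is a measure on $\R$ whose support has diameter less than every gap of $\nu$. Then $\mu$ consists of one cluster for each atom of $\nu$. The gaps between clusters are the \emph{outer gaps}, and they correspond to the gaps of $\nu$. The diameter of $g$ is less than $\pi$, so $\mu$ is balanced if and only if $\nu$ is.

\begin{lemma}\label{lemmark}
One can mark one gap of each balanced asymmetric measure, compatibly with rotations and scaling, so that the following holds. If $\mu=\nu*g$ is a factorization with $\nu$ balanced and asymmetric, then $\mu$ is asymmetric, and its marked gap is the outer gap that corresponds to the marked gap of $\nu$.
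\end{lemma}

\begin{proof}
Number the gaps of $\mu$ by $\Z/M\Z$. Let $W(i)\in\R^2$ record the length of the $i$-th gap and the logarithm of the ratio of the masses at its ends. Symmetries of $\mu$ correspond to periods of $W$. Up to translation and scaling of $\nu$, a factorization amounts to a proper divisor $s$ of $M$ and a class $J$ modulo $s$ such that $W(i+s)=W(i)$ for $i\notin J$. Here $J$ is the set of outer gaps, and the sequence attached to $\nu$ is $W|_J$ plus a constant.

Assume that $\nu$ is asymmetric. Suppose that $W$ has a period $s'$ that properly divides $M$. If $s$ divides $s'$, this is a period of $W|_J$. If not, $J+s'$ is another class modulo $s$, on which $W$ is constant, so $W|_J$ is constant. Both are impossible, so $\mu$ is asymmetric.

Let $(s',J')$ be a second factorization, so that $W(i+s')=W(i)$ on $J\setminus J'$. If $J\cap J'$ were empty, the same argument would give a symmetry of $\nu$. So $J\cap J'$ is a class modulo $s''=\operatorname{lcm}(s,s')$, outside which $W(i+s'')=W(i)$.

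We check that $s''<M$. Otherwise $s$ does not divide $s'$, and $W$ is constant on $J$ outside one point. The atoms of $\nu$ then have positions $0,\gamma,\dots,(l-1)\gamma<2\pi$ and masses $1,b,\dots,b^{l-1}$, up to rotation and scaling. As $\nu$ is balanced, $b^le^{il\gamma}=1$. So $b=1$ and $l\gamma=2\pi$, and $\nu$ has a symmetry.

Thus $J\cap J'$ comes from a factorization, and $\mu$ has a factorization with a smallest set of outer gaps. Call its first factor the core of $\mu$. The factorizations of $\nu$ correspond to those of $\mu$ whose outer gaps lie in $J$, so $\mu$ and $\nu$ have the same core. Cores are asymmetric. It remains to choose one gap in each core, up to rotation and scaling.
\end{proof}

\subsection{Proof of Theorem~\ref{thkey}}

Suppose that all the links $\mu_L$, for $L\subset H$, are invariant under one nontrivial rotation. By Proposition~\ref{proprot}, a unitary reflection of finite order with mirror $H$ permutes the lines through each multiple point of $H$. It fixes the lines through the double points of $H$, which are orthogonal to $H$ by \eqref{eqdunkl}. So it preserves $\A$.

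We therefore assume that the links have no common rotation, and we look for a contradiction. By Lemma~\ref{lemnode}, a rotation that preserves the two measures along an edge preserves all the measures at both ends of this edge. As $\Gamma_H$ is connected, it preserves all links. So the nonzero measures at each root are asymmetric.

\begin{lemma}\label{lemcluster}
At each node there are a balanced asymmetric measure $\nu$ and a closed interval, shorter than every gap of $\nu$, such that each nonzero measure at the node is $\nu*g$ for some positive $g$ supported in this interval.
\end{lemma}

\begin{proof}
We argue by induction on the size of the union of the supports at the node. The statement is clear at a root.

Let $f$ have an additive end, on an edge of length $\ell$ between the cells of $L$ and $L'$. Let $f'$ be the other end of this edge. By Corollary~\ref{cornode} and Lemma~\ref{lemedge}(1), the supports of $\mu_L$ and $\mu_{L'}$ are disjoint over the whole edge, except possibly at $f'$. So two gaps that overlap at $f'$ overlap all along the edge. By Lemma~\ref{lemedge}(2), the end at $f'$ is subtractive.

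By Corollary~\ref{cornode}, one of the two supports at $f'$, say that of $\mu_L$, contains all the supports at $f'$. The union of the supports at $f$ is larger, so the induction hypothesis applies at $f'$. There we have $\mu_L=\nu*g$ and $\mu_{L'}=\nu*g'$, and the support of $g'$ lies in that of $g$.

From $f'$ to $f$, the measure $\mu_{L'}$ slides by $\ell$, say to the right, and meets no atom of $\mu_L$. So none of its clusters reaches the next cluster of $\mu_L$. Hence $g$ and the translate of $g'$ by $\ell$ lie in a common interval that is shorter than every gap of $\nu$. The other measures at $f$ are positive combinations of these two.
\end{proof}

By Lemmas~\ref{lemmark} and~\ref{lemcluster}, every nonzero link $\mu_L$ is asymmetric. By Corollary~\ref{cortriple}, $H$ has no triple point. By \eqref{eqcount}, the number $t$ of double points of $H$ satisfies
\begin{equation}\label{eqt}
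t\geq2.
\end{equation}
The same two lemmas show that, at each node $f$, the marked gaps of all the nonzero measures have a common point $x_f$. When $f$ is a root these gaps coincide, and we take for $x_f$ their midpoint. Let $s_L(f)$ be the distance from $x_f$ to the left end of the marked gap of $\mu_L$, at a given corner of the cell of $L$. The link is balanced, so $0<s_L(f)<\pi$.

Let $e$ be an inner edge of length $\ell_e$, between the cells of $L$ and $L'$. Suppose that it goes from $f$ to $f'$ in the positive direction around $L$. Since the two measures slide by $\ell_e$, the number
\[
\tilde\ell_e=\ell_e+\big(s_L(f')-s_L(f)\big)+\big(s_{L'}(f)-s_{L'}(f')\big)
\]
lies in $2\pi\Z$. It exceeds $-2\pi$, so $\tilde\ell_e\geq0$.

If $\tilde\ell_e=0$, the two marked gaps have lifts that overlap all along the edge. The two ends cannot both be complex, since both nodes would then be roots and $\tilde\ell_e=\ell_e>0$. By Lemma~\ref{lemedge}(2), one end is additive. So $\tilde\ell_e\geq2\pi$ for every inner edge with no additive end.

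We count these edges. Let $\Gamma_H$ have $F$ nodes, of which $F_0$ lie on a double cell. It has $n+1$ cells, hence $F+n-1$ edges. By Lemma~\ref{lemnode}, exactly $F_0$ edges are not inner. By Corollary~\ref{cornode}, at most $F-F_0$ edges have an additive end. So
\[
\sum_{e\text{ inner}}\tilde\ell_e\geq2\pi(n-1).
\]

On the other hand, the increments of $s_L$ add up to zero around each multiple cell. They vanish on the edges that border a double cell, because both ends of such an edge are roots. So $\sum\tilde\ell_e$ is the total length of the inner edges. By \eqref{eqcount}, $\Gamma_H$ has length $\frac12\sum\pi k_L=2\pi n$, and the boundaries of the double cells account for $2\pi t$. Hence
\[
\sum_{e\text{ inner}}\tilde\ell_e=2\pi(n-t).
\]
We get $t\leq1$, which contradicts \eqref{eqt}. This proves Theorem~\ref{thkey}.\qed

\section{Applications to the classification of arrangements}\label{secappli}

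\subsection{Dimension three}

\begin{lemma}\label{lemgroup}
Let $\A$ be an irreducible Dunkl arrangement in $\C^d$. Suppose that each $H\in\A$ is the mirror of a unitary reflection of finite order that preserves $\A$. Then $\A$ is a reflection arrangement.
\end{lemma}

\begin{proof}
Choose one such reflection for each $H$, and let $G$ be the group they generate. An element of $G$ that fixes every $H$ commutes with the $P_H$, so it is scalar. Since $\det G$ is finite, $G$ is finite. For each $G$-orbit of mirrors, there is a character of $G$ that is nontrivial on the reflections with mirror in this orbit and trivial on all other reflections \cite[Ch.~9]{LT}. So each orbit contains the mirror of a generator, and it is contained in $\A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thhir}]
For $n=1$ the arrangement is a triangle. For $n\geq2$, apply Proposition~\ref{propdunkl}, Theorem~\ref{thkey} and Lemma~\ref{lemgroup}. Conversely, let $\A$ be the set of mirrors of an irreducible finite unitary reflection group. Each $S_L$ commutes with the reflections that fix $L$, so $\A$ is an irreducible Dunkl arrangement, hence a Hirzebruch arrangement. Table~\ref{tablist} lists the mirror arrangements of the groups of rank three in \cite{ST}.
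\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem~\ref{thdim}]
Fix $H\in\A$. For $L\subset H$ with $k_L\geq3$, consider the unitary maps that fix $H$ pointwise and permute the hyperplanes through $L$. They form a finite cyclic group, whose order we call $r_L$. By Lemma~\ref{lemgroup}, it suffices to show that the $r_L$ have a common divisor greater than one.

The hyperplanes through a subspace of codimension three form a Dunkl arrangement in the quotient. Since $\A$ is irreducible, each of our $L$ contains such a subspace for which this arrangement is irreducible. For two of them, $L$ and $L'$, the intersection $L\cap L'$ also has this property. By Theorem~\ref{thhir}, $L$ and $L'$ are then multiple points on one line of an arrangement of Table~\ref{tablist}.

If this line is the mirror of a reflection of order two, $r_L$ and $r_{L'}$ are even. The other lines of the table are of two kinds. The first are the coordinate lines of $G(m,1,3)$ with $m$ odd, on which $r_L=m$ at both multiple points. The second are the mirrors of order three of $G_{25}$ and $G_{26}$. At a multiple point of such a mirror, the lines form a regular tetrahedron or a triangular bipyramid with apex $H$, and $r_L=3$.

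So each $r_L$ exceeds one, and any two of them are both even or equal. They are therefore all even or all equal.
\end{proof}

\begin{thebibliography}{dBP2}

\bibitem[BHH]{BHH} G.~Barthel, F.~Hirzebruch and T.~H\"ofer, \emph{Geradenkonfigurationen und algebraische Fl\"achen}, Vieweg, 1987.

\bibitem[Bes]{Bes} D.~Bessis, \emph{Finite complex reflection arrangements are $K(\pi,1)$}, Ann. of Math. \textbf{181} (2015).

\bibitem[BM]{BM} S.~Bronstein and A.~Maret, \emph{Tykhyy's conjecture on finite mapping class group orbits}, arXiv:2409.04379.

\bibitem[CHL]{CHL} W.~Couwenhoven, G.~Heckman and E.~Looijenga, \emph{Geometric structures on the complement of a projective arrangement}, Publ. Math. IH\'ES \textbf{101} (2005).

\bibitem[CM]{CM} G.~Cousin and D.~Moussard, \emph{Finite braid group orbits in $\mathrm{Aff}(\C)$-character varieties of the punctured sphere}, arXiv:1604.04234.

\bibitem[dBP1]{dBP1} M.~de Borbon and D.~Panov, \emph{Dunkl connections on $\C^2$ and spherical metrics}, preprint.

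\bibitem[dBP2]{dBP2} M.~de Borbon and D.~Panov, \emph{The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections}, preprint.

\bibitem[Del]{Del} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. \textbf{163}, Springer, 1970.

\bibitem[DM]{DM} P.~Deligne and G.~D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986).

\bibitem[Dub]{Dub} B.~Dubrovin, \emph{On almost duality for Frobenius manifolds}, Amer. Math. Soc. Transl. Ser.~2 \textbf{212} (2004).

\bibitem[EV]{EV} P.~Etingof and A.~Varchenko, \emph{Periodic and quasi-motivic pencils of flat connections}, preprint, 2024.

\bibitem[GMN]{GMN} D.~Gaiotto, G.~Moore and A.~Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. \textbf{234} (2013).

\bibitem[Her]{Her} C.~Hertling, \emph{Frobenius manifolds and moduli spaces for singularities}, Cambridge University Press, 2002.

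\bibitem[Hir]{Hir} F.~Hirzebruch, \emph{Algebraic surfaces with extreme Chern numbers (report on the thesis of Th.~H\"ofer, Bonn 1984)}, Russian Math. Surveys \textbf{40} (1985).

\bibitem[KN]{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979.

\bibitem[Lan]{Lan} A.~Langer, \emph{Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. \textbf{86} (2003).

\bibitem[LLL]{LLL} Y.~H.~J. Lam, A.~Landesman and D.~Litt, \emph{Finite braid group orbits on $\mathrm{SL}_2$-character varieties}, arXiv:2308.01376.

\bibitem[LiT]{LiT} O.~Lisovyy and Y.~Tykhyy, \emph{Algebraic solutions of the sixth Painlev\'e equation}, J. Geom. Phys. \textbf{85} (2014).

\bibitem[LT]{LT} G.~I. Lehrer and D.~E. Taylor, \emph{Unitary reflection groups}, Cambridge University Press, 2009.

\bibitem[Olv]{Olv} F.~W.~J. Olver, \emph{Asymptotics and special functions}, Academic Press, 1974.

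\bibitem[Pan1]{Pan1} D.~Panov, \emph{Polyhedral K\"ahler manifolds}, Geom. Topol. \textbf{13} (2009).

\bibitem[Pan2]{Pan2} D.~Panov, \emph{Real line arrangements with the Hirzebruch property}, Geom. Topol. \textbf{22} (2018).

\bibitem[Per]{Per} J.~V. Pereira, \emph{Vector fields, invariant varieties and linear systems}, Ann. Inst. Fourier \textbf{51} (2001).

\bibitem[Shi]{Shi} G.~Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton University Press, 1971.

\bibitem[ST]{ST} G.~C. Shephard and J.~A. Todd, \emph{Finite unitary reflection groups}, Canad. J. Math. \textbf{6} (1954).

\end{thebibliography}

\end{document}
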